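\documentclass[a4paper,10pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{nota}[thm]{}
\numberwithin{equation}{section}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\La}{\Lambda}
\newcommand{\bo}{\beta^{\circ}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\oE}{\overline{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Asymptotic Brill--Noether existence for components of N\'eron models}
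\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic form of Baker's Brill--Noether existence conjecture,
with the optimal constant, for all subdivisions of stable graphs with
comparable edge lengths. If such a graph has genus $g$, it carries a divisor of
degree $d$ and rank at least $r$ whenever $(r+1)(g-d+r)\leq(1-\eps)g$ and both
factors exceed a fixed power of $\log g$. In particular it carries a divisor of
degree $g-1$ and rank at least $(1-o(1))\sqrt g$. The stable graph is arbitrary,
and the lengths may be arbitrarily large. Geometrically, the theorem produces
components of high rank in the N\'eron model of a Jacobian, with no base change.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

Consider a stable curve $X$ of genus $g$ with smooth rational components, and a
one-parameter smoothing of it. At a node $e$ the total space has local equation
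$xy=t^{\ell_e}$. After resolving these singularities, the special fiber has dual
graph $G$, obtained from that of $X$ by subdividing each edge $e$ into $\ell_e$
edges. The components of the special fiber of the N\'eron model of the degree-$d$
Jacobian correspond to the multidegree classes of total degree $d$, that is, to
the elements of $\Pic^d(G)$; see \cite{raynaud} and \cite{type}. For a regular
smoothing they also index the components of a compactified Jacobian of N\'eron
type.

Every such class has a rank, defined by M. Baker and S. Norine in \cite{BN}. By
the specialization lemma of \cite{baker}, a line bundle with $r+1$ independent
sections on the generic fiber specializes to a component of rank at least $r$. Set
$$
a:=r+1,\qquad b:=g-d+r.
$$
If $ab\leq g$, classical Brill--Noether theory provides such a line bundle, but
only after a base change, which replaces $G$ by a subdivision. Baker conjectured
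that $G$ itself has a divisor of degree $d$ and rank at least $r$
\cite[Conj.~3.9(1)]{baker}. In other words, a component of the expected rank
should already be present in the original N\'eron model.

L. Caporaso approached this conjecture through compactified Jacobians in
\cite{capBN}, but the argument has a gap; see \cite{BJ}. Subdividing can create
special divisors \cite{DSW}, and K. Christ and Q. Ma have bounded the order of a
sufficient subdivision \cite{CM}. The conjecture is known in genus at most $5$
\cite{AR} and for special families, among them complete graphs and cacti; see
\cite{man2} for references. The results closest to ours are due to M. Manjunath
and concern degrees near $g-1$, where the predicted rank is about $\sqrt g$. He
treated sufficiently dense graphs in \cite{man1}, and in \cite{man2} he obtained
the predicted rank, up to a constant factor, for several families of regular
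expanders.

Here we make no assumption on the dual graph of $X$. We only ask that the numbers
$\ell_e$ be comparable with one another. Let $\kappa$ be the ratio between the
largest and the smallest of them. Theorem~\ref{main} says that, for an absolute
constant $C$ and every $0<\eps\leq 1/2$, the graph $G$ has a divisor of degree $d$
and rank at least $r$ as soon as
$$
ab\leq(1-\eps)g\qquad\text{and}\qquad
\min\{a,b\}\geq\Bigl(\frac{\kappa\log g}{\eps}\Bigr)^{C}.
$$
The factor $1-\eps$ cannot be replaced by a number larger than $1$, already for
$\kappa\leq3$; see Remark~\ref{sharp}. In degree $g-1$ we get rank at least
$\sqrt g-O(g^{1/2-c})$, with $\kappa$ allowed to be as large as $g^c$, for an
absolute $c>0$.

This falls short of the full conjecture. We do not reach the bound $ab=g$, we do
not treat small ranks (in particular the gonality), and we do not allow lengths
of wildly different sizes.

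The proof uses potential theory on $G$. In the principal case we find slightly
more than $a$ disjoint subgraphs, each of genus slightly more than $b$. We then
construct one divisor $D$ whose balayage onto each of them is effective, with a
small surplus on the boundary. Given an effective divisor $E$ of degree $r$, an
obstacle problem selects one subgraph on which this surplus pays for $E$, and it
follows that $D-E$ is equivalent to an effective divisor. The errors caused by
integrality are bounded flows. We control them with the localization theorem of
A. Schild, S. Rao and N. Srivastava \cite{SRS}. The other borrowed tools are
expander decomposition \cite{KVV}, the random partitions of \cite{MPX}, and
P. Seymour's $6$-flow theorem \cite{seymour}. Our obstacle problem combines the
divisible sandpile of \cite{LP} with the total variation penalty of \cite{ROF}.

\begin{nota}{\it Notations and conventions.}\label{not}
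\begin{enumerate}
\item
Graphs are finite and may have multiple edges. By $G$ we denote a connected
loopless graph of genus (first Betti number) $g\geq2$.
\item
A divisor is an integer-valued function on the vertices, and a real divisor is a
real-valued one. We write $A(S):=\sum_{v\in S}A(v)$. The canonical divisor of $G$
is $K(v):=\operatorname{val}(v)-2$.
\item
A {\it flow} $\xi$ is a real function on oriented edges which changes sign with
the orientation. Its divergence $\dv\xi(v)$ is the sum of its values on the edges
leaving $v$. A function $h$ on the vertices defines the flow $dh$, whose value on
an edge from $v$ to $w$ is $h(w)-h(v)$. With the standard pairings,
$\langle\dv\xi,h\rangle=-\langle\xi,dh\rangle$. Inequalities such as
$|\xi|\leq w$ are meant edge by edge.
\item
For a set $S$ of vertices, $e(S)$ is the number of edges with both ends in $S$,
$\delta S$ is the set of edges with exactly one end in $S$, and $\vol S$ is the
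sum of the valencies of its vertices. A {\it cross edge} of a partition of the
vertices is an edge joining two different classes.
\end{enumerate}
\end{nota}

\begin{nota}{\it Ranks.}
Two divisors are equivalent if they differ by $\dv df$ with $f$ integer-valued. A
divisor $D$ has rank at least $r$ if $D-E$ is equivalent to an effective divisor
for every effective $E$ of degree $r$. By the Riemann--Roch theorem of \cite{BN},
the map $D\mapsto K-D$ shows that our existence problem is symmetric in $a$ and
$b$. Note that $d=g-1+a-b$.
\end{nota}

\begin{lemma}\label{potential}
If a divisor $D$ on $G$ is not equivalent to an effective divisor, there are an
injective function $u:V(G)\to\mathbb R$ and a flow $\varphi$ such that
$$
D\leq K/2+\dv\varphi,\qquad|\varphi-du|\leq1/2,\qquad
\varphi\geq1/2\ \text{ wherever }du>0.
$$
\end{lemma}

\begin{proof}
By \cite[Thm.~3.3]{BN} there are an ordering $v_1,\dots,v_n$ of the vertices and
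an integer-valued $f$ with $D\leq\nu+\dv df$, where $\nu(v)+1$ is the number of
edges joining $v$ to earlier vertices. Set $u(v_i):=f(v_i)-i/n$. On each edge,
oriented towards its earlier end, set $\varphi:=df+1/2$.
\end{proof}

\begin{nota}{\it The underlying network.}\label{setup}
Contracting the separating edges of $G$ preserves divisor classes and their
ranks \cite[Sec.~5]{BN2}. The resulting graph is a subdivision of a unique graph
with all valencies at least $3$, possibly with loops. The {\it length} $\ell_e$
of an edge of the latter is the number of edges into which it is subdivided. We
define $\kappa=\kappa(G)$ as the ratio between the largest and the smallest
length.

From now on $G$ has no separating edges. Cutting each loop into two nearly equal
parts, we view $G$ as a subdivision of a loopless graph $\Gamma$ with $m\leq4g$
edges. We give $\Gamma$ the conductances
$$
c_e:=\frac{\max_{e'}\ell_{e'}}{\ell_e}\in[1,3\kappa].
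$$
Functions on $\Gamma$ are extended to $G$ linearly along the subdivided edges,
flows as constants, and real divisors by zero. Conversely, a divisor $E$ on $G$
defines a real divisor $\oE$ on $\Gamma$, of the same degree, by
$\langle\oE,h\rangle=\langle E,h\rangle$. If $E\geq0$ then $\oE\geq0$.

We fix a real number $\La$ with
$$
A_0\,\kappa\log^2g\leq\La\leq g,
$$
where $A_0$ is a sufficiently large absolute constant. Powers of $\La$ will absorb
absolute constants and factors $\kappa$ and $\log g$. The exponents are not
optimized.

In a connected network, let $T$ be the linear map sending a flow to the unique
flow of the form $c\,dh$ with the same divergence. Let $|T|$ be the matrix of
absolute values of its entries.
\end{nota}

\begin{fact}[\cite{SRS}]\label{local}
In a connected network with $n\geq2$ vertices, the symmetric matrix with entries
$c_e^{-1/2}|T_{ee'}|c_{e'}^{1/2}$ has operator norm $O(\log^2n)$.
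\end{fact}

Merging parallel edges does not change this norm. Hence $|T|$ has $\ell^2$
operator norm at most $\La-1$, both for $\Gamma$ and for any network obtained from
$\Gamma$ by identifying vertices and deleting the resulting loops.

\begin{nota}{\it Expanders.}\label{exp}
Let $0<\alpha<1$. A set $X\subset V(\Gamma)$ is an {\it $\alpha$-expander} if
every $S\subset X$ is joined to $X\smallsetminus S$ by at least
$\alpha\min\{\vol S,\vol(X\smallsetminus S)\}$ edges. In the subgraph induced on
$X$, the volume of a ball grows by a factor at least $1+\alpha$ at each step until
it exceeds $\vol X/2$. So this subgraph has diameter at most $\La/\alpha-1$. We
call $X$ {\it bridgeless} if this subgraph has no separating edge.
\end{nota}

\begin{lemma}\label{decomp}
A partition of $V(\Gamma)$ with $k$ cross edges has a refinement with at most
$3k+\La\alpha m$ cross edges, in which every class of volume larger than
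$2/\alpha$ is a bridgeless $\alpha$-expander.
\end{lemma}

\begin{proof}
Split classes along violating sets until all of them are $\alpha$-expanders. A
vertex lies on the side of smaller volume at most $\log_2(2m)$ times, so there are
now $k'\leq k+2\alpha m\log_2(2m)$ cross edges.

Let $X$ be a class with $\vol X>2/\alpha$. Each separating edge of $X$ has exactly
one side of volume at most $1/\alpha$; orient the edge away from that side. All
these edges point towards one $2$-edge-connected component $X_0$ of $X$. Replace
$X$ by $X_0$ and the connected components of $X\smallsetminus X_0$. The latter
have volume at most $1/\alpha$. The set $X_0$ is an $\alpha$-expander, because
each of its cuts extends to a cut of $X$ with the same edges. Every component of
$X\smallsetminus X_0$ creates one new cross edge, and it meets an old one, since
$\Gamma$ has no separating edges. So we end with at most $3k'$ cross edges.
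\end{proof}

\section{Multidegree classes of large rank}

\begin{nota}{\it Balayage and wells.}\label{bal}
Let $C\subset V(\Gamma)$ be nonempty. An edge of $\Gamma$ is {\it inner} if both
its ends are in $C$, and {\it outer} otherwise; the same words apply to the edges
of $G$ subdividing it. Let $\tC\subset G$ consist of $C$ and the subdivided inner
edges, and let $K_C$ be the canonical divisor of this possibly disconnected graph.
Let $\partial C\subset C$ be the set of vertices meeting $\delta C$.

For a vertex $z$ of $\tC$, let $\pi_z$ be the function on $V(G)$ which is $1$ at
$z$, is $0$ on the rest of $\tC$, and is harmonic outside $\tC$. Then $\pi_z\geq0$
and $\sum_z\pi_z=1$. For a real divisor $A$ on $G$ we set
$$
\beta_CA(z):=\langle A,\pi_z\rangle,\qquad
\bo_CA(z):=\sum_{v\notin\tC}A(v)\pi_z(v).
$$
The {\it balayage} $\beta_CA=A|_{\tC}+\bo_CA$ has the same degree as $A$, and
$\bo_CA$ is supported on $\partial C$. Both operators preserve inequalities. The
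{\it defect} of $C$ is the real divisor
$$
n_C(z):=\#\{e\in\delta C:\ z\in e\}+\sum_{e\text{ outer}}|d\pi_z(e)|.
$$
It is supported on $\partial C$, where it is at least $1$. The sum may be taken in
$G$ or in $\Gamma$, as $\pi_z$ is linear along subdivided outer edges.

For any flow $\xi$ on $G$, summation by parts over the outer edges gives
\begin{equation}\label{parts}
\bo_C(\dv\xi)(z)=-\langle\xi,d\pi_z\rangle_{\out}-\dv_{\out}\xi(z).
\end{equation}
In particular
\begin{equation}\label{bounded}
|\xi|\leq1\quad\Longrightarrow\quad|\bo_C(\dv\xi)|\leq n_C.
\end{equation}
If $h$ is a function on $\Gamma$ which is constant on $C$, then
$\langle c\,dh,d\pi_z\rangle_{\out}=0$ by harmonicity, and therefore
\begin{equation}\label{const}
\bo_C(\dv c\,dh)=-(\dv c\,dh)|_C.
\end{equation}
\end{nota}

\begin{defi}\label{well}
We say that $C$ is a {\it well of depth $p$ and strength $t>0$} if there is a
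divisor $A$ on $C$, of degree $e(C)-\#C-p$, such that every ordering of the
vertices of $\tC$ has a nonempty initial segment $S$ with
$$
\chi_A(S):=A(S)+\#S-e(S)\geq t.
$$
Here $e(S)$ is computed in $\tC$.
\end{defi}

The number $\chi_A(S)$ is the Euler characteristic of a line bundle of multidegree
$A$ on the subcurve corresponding to $S$.

\begin{example}\label{zero}
Every $C$ is a well of depth $e(C)-\#C$ and strength $1$: take $A=0$, and let $S$
consist of the first vertex.
\end{example}

\begin{lemma}\label{strong}
Suppose that $C$ contains disjoint bridgeless $\alpha$-expanders $X_1,\dots,X_k$,
with $k\geq1$ and $e(X_j)\geq v>0$ for all $j$. Then $C$ is a well of depth
$\sum_j\lfloor\alpha e(X_j)/50\rfloor$ and strength $\alpha v/20$.
\end{lemma}

\begin{proof}
Let $X$ be one of the $X_j$, set $e:=e(X)$, and let $\vol_X$ denote volume in the
subgraph induced on $X$. By \cite{seymour} this subgraph has an orientation
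carrying a circulation with values in $\{1,\dots,5\}$. So at least one sixth of
the edges of any cut point in each direction. The number $f_X(S)$ of its edges
entering $S\subset X$ is a submodular function of $S$, and
\begin{equation}\label{sixth}
f_X(S)\geq\frac\alpha6\min\{\vol_XS,\ 2e-\vol_XS\}.
\end{equation}

Call $S$ small if $\vol_XS\leq e$. We claim that there is an effective divisor
$H_X$ on $X$, of degree $\lfloor\alpha e/50\rfloor$, with $H_X(S)\leq f_X(S)$ for
all small $S$. Suppose $H$ satisfies these inequalities and has lower degree. By
\eqref{sixth}, a small set for which equality holds has $\vol_XS\leq0.12\,e$. The
union of two such sets is small, and equality holds for it by submodularity. So
there is a largest such set, and it is not $X$. We may add to $H$ any vertex
outside it. The claim follows by induction.

Orient the remaining inner edges arbitrarily, and orient $\tC$ accordingly. Let
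$A:=\operatorname{indeg}-1-\sum_jH_{X_j}$. This divisor is supported on $C$, has
the required degree, and satisfies
$$
\chi_A(S)\geq\sum_j\bigl(f_{X_j}(S\cap X_j)-H_{X_j}(S\cap X_j)\bigr).
$$
Given an ordering, take the first initial segment $S$ such that
$\vol_X(S\cap X)\geq e(X)/2$ for one of the expanders $X$. As $\Gamma$ has no
loops, $\vol_X(S\cap X)\leq3e(X)/2$. By \eqref{sixth} the term corresponding to
$X$ is at least $(1/12-1/50)\alpha e(X)\geq\alpha v/20$. All other terms are
nonnegative.
\end{proof}

Wells give a criterion for effectivity.

\begin{lemma}\label{criterion}
Let $C$ be a well of strength $t$, with $A$ as in Definition~\ref{well}. Let $D$
be a divisor on $G$ such that
$$
\beta_C(D-K/2)\geq A-K_C/2+n_C/2-Z
$$
for a real divisor $Z\geq0$ of degree less than $t$. Then $D$ is equivalent to an
effective divisor.
\end{lemma}

\begin{proof}
Suppose not, and take $u$ and $\varphi$ from Lemma~\ref{potential}. Order the
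vertices of $\tC$ by decreasing values of $u$, and let $S$ be an initial segment
with $\chi_A(S)\geq t$. Put $\pi:=\sum_{z\in S}\pi_z$ and $\theta:=\min_Su$. Let
$k$ be the number of edges of $\tC$ with exactly one end in $S$.

We have $\dv_{\out}d\pi\leq0$ on $S$, and $\dv_{\out}d\pi\geq0$ on the rest of
$\tC$. Hence
$$
\langle du,d\pi\rangle_{\out}
=-\sum_{z\in\tC}(u(z)-\theta)\dv_{\out}d\pi(z)\geq0,
$$
and so $\langle\varphi,d\pi\rangle_{\out}\geq-n_C(S)/2$. The inner edges
contribute at least $k/2$ to $\langle\varphi,d\pi\rangle$. Therefore
$$
\langle D-K/2,\pi\rangle\leq-\langle\varphi,d\pi\rangle\leq-k/2+n_C(S)/2.
$$
On the other hand $A(S)-K_C(S)/2=\chi_A(S)-k/2$. So the hypothesis yields
$\chi_A(S)\leq Z(S)<t$, a contradiction.
\end{proof}

A single divisor can be adapted to many disjoint wells at once. For sets
$C_1,\dots,C_N$ we write $\beta_i$, $\bo_i$, $n_i$, $K_i$ for the objects attached
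to $C_i$.

\begin{lemma}\label{interpolate}
Let $C_1,\dots,C_N$, with $N\geq2$, be disjoint wells of strength $t$ and depths
$p_i$. Let $\sigma\geq0$ be a real divisor on $\Gamma$, let $\gamma\geq0$, and
assume
$$
p_i\geq b-a+\deg\sigma+(\gamma+3)\deg n_i\qquad\text{for all }i.
$$
Then there is a divisor $D$ of degree $d$ on $G$ with the following property. Let
$E$ be effective, and suppose that for some $i$ and some real divisor $Z\geq0$ on
$C_i$
\begin{equation}\label{goal}
\bo_i\oE\leq\bo_i\sigma+\gamma n_i+Z,\qquad\oE(C_i)+\deg Z<t.
\end{equation}
Then $D-E$ is equivalent to an effective divisor.
\end{lemma}

\begin{proof}
Let $A_i$ be the divisor of the well $C_i$. Since $\deg(A_i-K_i/2)=-p_i$ and
$\deg n_i>0$, there is $\theta_i\geq\gamma+3$ for which
$$
B_i:=A_i-K_i/2+\bo_i\sigma+\theta_in_i
$$
has degree $a-b$. Let $D_0$ be $\sum A_i$ plus a multiple of a vertex of
$\partial C_1$, chosen so that $\deg D_0=d$. Then $B_i-\beta_i(D_0-K/2)$ lies in
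the space $W_i$ of real divisors of degree $0$ supported on $\partial C_i$.

The endomorphism $(Y_i)_i\mapsto(\beta_iY)_i$ of $\bigoplus W_i$, where
$Y=\sum Y_i$, is bijective. Indeed, suppose that $\beta_iY=0$ for all $i$. Write
$Y_i=\dv dh_i$ on $G$, and set $h=\sum h_i$. As $h_i$ is harmonic outside $\tC_i$,
we have $\langle Y,h_i\rangle=\langle\beta_iY,h_i\rangle=0$. Summing over $i$
gives $\langle dh,dh\rangle=0$. Thus $Y=0$, and every $Y_i$ vanishes because their
supports are disjoint.

So there is a real divisor $D^*=D_0+Y$ with $\beta_i(D^*-K/2)=B_i$ for every $i$.
It is supported on $V(\Gamma)$ and is integral outside $\bigcup\partial C_i$.
List $V(\Gamma)$ in depth-first order for a rooted spanning tree, and define $D$
by rounding down the partial sums of $D^*$. Integer entries are unchanged, and the
sum of $D-D^*$ over any interval of the list has absolute value less than $1$.
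The descendants of a vertex form an interval, so $D-D^*=\dv\xi$ with $|\xi|\leq1$.
By \eqref{bounded} we get $|\beta_i(D-D^*)|\leq2n_i$, that is,
$$
\beta_i(D-K/2)\geq A_i-K_i/2+\bo_i\sigma+(\gamma+1)n_i.
$$

Finally, the functions $\pi_z$ are linear along subdivided outer edges. Hence
$\beta_iE=\bo_i\oE+Z_0$, where $Z_0\geq0$ has degree $\oE(C_i)$. Under
\eqref{goal}, Lemma~\ref{criterion} applies to $D-E$ with $Z+Z_0$ in place of $Z$.
\end{proof}

\begin{nota}{\it Choosing a well.}
We must now find, for every $E$ of degree $a-1$, an index satisfying \eqref{goal}.
The next lemma bounds an arbitrary divisor by a fixed one, up to a bounded flow
and a term whose support has few boundary edges.
\end{nota}

\begin{lemma}\label{sweep}
Let $y,\sigma\geq0$ be real divisors on $\Gamma$ with $\deg y<\deg\sigma$, and let
$\gamma>0$. There is a function $u\geq0$ on $V(\Gamma)$, with support $U$, such
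that the following hold.
\begin{enumerate}
\item
$\gamma\,\#\delta U+\sigma(U)\leq\deg y$.
\item
For every $\theta>0$, the function $u_\theta:=\min\{u,\theta\}$ satisfies
$\sum_edu_\theta(e)^2\leq\theta\deg y$.
\item
For every $C$ we have $\bo_Cy\leq\bo_C\sigma+\gamma n_C+Z$, where $Z(z)$ is the
sum of $c_eu(w)$ over the edges $e=zw$ of $\delta C$ at $z\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ minimize the convex function
$$
\frac12\sum_ec_e\,du(e)^2+\gamma\sum_e|du(e)|+\langle\sigma-y,u\rangle
$$
on the cone $u\geq0$. It is coercive there, since $\deg y<\deg\sigma$. The
optimality conditions give a flow $\xi$, with $|\xi|\leq\gamma$ and $\xi=\gamma$
wherever $du>0$, such that
\begin{equation}\label{KKT}
y\leq\sigma-\dv(c\,du+\xi),\qquad\text{with equality on }U.
\end{equation}
If $\psi$ is nondecreasing and $\psi(0)=0$, pairing with $\psi(u)$ gives
$$
\sum_e\bigl(c_e|du(e)|+\gamma\bigr)\,|d\psi(u)(e)|+\langle\sigma,\psi(u)\rangle
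=\langle y,\psi(u)\rangle.
$$
The choices $\psi(u)=1_U$ and $\psi(u)=u_\theta$ prove (1) and (2).

For (3), write $u=u_0+h$, where $h\geq0$ equals $u$ on $C$ and is harmonic outside
$C$. By \eqref{const},
$$
-\bo_C(\dv c\,du)=-\bo_C(\dv c\,du_0)=(\dv c\,du_0)|_C\leq Z.
$$
Now apply $\bo_C$ to \eqref{KKT} and use \eqref{bounded}.
\end{proof}

We say that $C_1,\dots,C_N$ have {\it overlap at most $\omega$} if there are
connected subgraphs $\Gamma_i\subset\Gamma$, containing $C_i$ and all edges of
$\delta C_i$, such that every edge lies in at most $\omega$ of them.

\begin{prop}\label{many}
Let $C_1,\dots,C_N$, with $N\geq2$, be disjoint wells of strength $t\geq1$, depths
$p_i$ and overlap at most $\omega$. Assume
$$
Nt\geq(1+1/\La)a,\qquad p_i\geq b-a+Nt+2\La t\omega\deg n_i\quad\text{for all }i.
$$
Then $G$ has a divisor of degree $d$ and rank at least $r$.
\end{prop}

\begin{proof}
Choose $x_i\in C_i$, and apply Lemma~\ref{interpolate} with $\sigma=t\sum x_i$ and
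$\gamma=(\La+1)t\omega$. Let $E$ be effective of degree $a-1$, and let $I$ be the
set of indices with $\oE(C_i)\geq t$. For each $i\in I$, move a mass $t$ of
$\oE|_{C_i}$ to $x_i$ along a spanning tree of $\Gamma_i$. This gives
$$
\oE=y+t\sum_{i\in I}x_i+\dv\xi,\qquad
y\geq0,\quad|\xi|\leq t\omega,\quad\deg y=a-1-t\,\#I.
$$

Apply Lemma~\ref{sweep} to $y$ and $t\sum_{i\notin I}x_i$, with parameter
$\La t\omega$. By part (1), at most $(\deg y)/t$ indices $i\notin I$ have
$x_i\in U$, and at most $(\deg y)/(\La t)$ of the $\Gamma_i$ contain an edge of
$\delta U$. As
$$
\#I+\frac{\deg y}{t}+\frac{\deg y}{\La t}\leq\Bigl(1+\frac1\La\Bigr)\frac{a-1}t<N,
$$
there is $i\notin I$ such that $\Gamma_i$ does not meet $U$. For this index $Z=0$
in part (3). Together with \eqref{bounded}, this proves \eqref{goal}.
\end{proof}

If the wells lie in expanders and are very strong, far fewer of them are needed.

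\begin{prop}\label{few}
Let $X_1,\dots,X_N$, with $2\leq N\leq a$, be disjoint $\alpha$-expanders, and set
$q:=a/N$. Suppose that each $X_i$ contains a well $C_i$ of strength
$\La^3(q/\alpha)^2$ and of depth at least $b+10a+4\deg n_i$. Then $G$ has a
divisor of degree $d$ and rank at least $r$.
\end{prop}

\begin{proof}
Let $\sigma$ put mass $10q$ on each $X_i$, in proportion to the valencies. Apply
Lemma~\ref{interpolate} with $\gamma=1$. Given $E$ effective of degree $a-1$,
apply Lemma~\ref{sweep} to $y=\oE$ and $\sigma$, with $\gamma=1$. Set
$\theta:=20q\La/\alpha$.

An edge meets at most two of the $X_i$. So, by parts (1) and (2), each of the
following conditions fails for fewer than $N/5$ indices:
\begin{itemize}
\item $\oE(C_i)<5q$;
\item $\vol(U\cap X_i)<\vol X_i/2$;
\item fewer than $10q$ edges of $\delta U$ meet $X_i$;
\item the sum of $du_\theta(e)^2$ over the edges meeting $X_i$ is less than
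$10q\theta$.
\end{itemize}
Fix $i$ satisfying all four. Then $u$ has a zero in $X_i$. By the diameter bound
of \ref{exp} and the Cauchy--Schwarz inequality,
$u_\theta^2\leq10q\theta\La/\alpha=\theta^2/2$ on $X_i$ and on its neighbors.
Hence $u<\theta$ there.

By expansion, $\vol(U\cap X_i)\leq10q/\alpha$. An edge of $\delta C_i$ whose outer
end is in $U$ either lies in $\delta U$ or meets $U\cap X_i$, so there are at most
$20q/\alpha$ such edges. Thus the divisor $Z$ of part (3) satisfies
$$
\oE(C_i)+\deg Z\leq5q+3\kappa\theta\cdot20q/\alpha<\La^3(q/\alpha)^2,
$$
and \eqref{goal} holds.
\end{proof}

\begin{nota}{\it Sets with small defect.}
A set with few boundary edges need not have small defect, because the network
outside it may join distant parts of it. We shall avoid this by assembling our
wells from pieces which are close to each other in a metric adapted to bounded
flows.
\end{nota}

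\begin{prop}\label{cells}
Let $R\geq1$ and $0<W\leq m$. Let $\mathcal P$ be a partition of $V(\Gamma)$ with
at most $m/R^2$ cross edges. Then there are disjoint subsets of $V(\Gamma)$,
called {\rm cells}, each contained in a class of $\mathcal P$, and an arrangement
of the cells into at most $\La m/W$ sequences, called {\rm rows}, with the
following properties.
\begin{enumerate}
\item
The vertices lying in no cell have total volume at most $6m/\La$. At most
$\La^4m/R$ edges belong to $\delta Y$ for some cell $Y$.
\item
Let $C_1,\dots,C_N$ be sets of volume at least $W/\La^3$. Suppose that each $C_i$
is a union of some of the cells in an interval of a row, and that these intervals
are disjoint. Then the $C_i$ have overlap at most $\La^4$, and
$$
\sum_i\deg n_i\leq\La^{10}m/\sqrt R.
$$
\end{enumerate}
\end{prop}

\begin{proof}
{\it The metric.}
Set $\tau:=\mathbf 1+|T|\mathbf 1$, a function on the edges of $\Gamma$. By
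Fact~\ref{local},
\begin{equation}\label{tau}
\sum_e\tau_e^2\leq\La^2m,\qquad\sum_e\tau_e\leq\La m.
\end{equation}
In this proof distances refer to the path metric with edge lengths $\tau_e$. Let
$\rho(x)$ be the least radius of a closed ball around $x$ of volume at least $W$.
The function $\rho$ is $1$-Lipschitz. Put $R_j:=2^jR$ and $w_j:=R_j/\La^2$. By
\eqref{tau}, only $O(\log g)$ values of $j\geq0$ will occur.

{\it Random partitions.}
For each $j$ we partition $V(\Gamma)$ into {\it $j$-parts} as in \cite{MPX}. Let
$n=\#V(\Gamma)$. Give each vertex $y$ an independent exponential variable $s_y$ of
mean $\mu=R_j/(4\log2n)$, and assign $x$ to the vertex $y$ maximizing
$s_y-\dist(x,y)$. The vertices of a geodesic from $x$ to $y$ are then assigned to
$y$, so the parts are connected. Since the exponential law has no memory, the two
largest values of $s_y-\dist(x,y)$ differ by at most $2w$ with probability at most
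$2w/\mu$. If they differ by more, the ball of radius $w$ around $x$ lies in one
part.

We condition on the event $\max s_y\leq R_j/4$, which has probability at least
$1/2$. The $j$-parts then have diameter at most $R_j/2$. Let $m_j(x)$ be the
distance from $x$ to the complement of its $j$-part, truncated at $R_j$. This
function is $1$-Lipschitz, and
\begin{equation}\label{pad}
\operatorname{Prob}\bigl(m_j(x)<2w_j\bigr)\leq32\log(2n)/\La^2\leq1/\La.
\end{equation}

{\it The cells.}
Choose $s\in[1,2]$ uniformly and independently. The {\it level} of $x$ is the
least $j\geq0$ with $\rho(x)\leq sR_j$. Call $x$ {\it good} if $m_j(x)\geq sw_j$,
where $j$ is its level. For $j\geq1$ a {\it $j$-block} is a $j$-part. A
{\it $0$-block} is a connected component of the intersection of a $0$-part with a
class of $\mathcal P$. A cell of level $j$ is the set of good vertices of level
$j$ lying in a given $j$-block and in a given class of $\mathcal P$, provided it
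is nonempty.

By \eqref{pad} the vertices which are not good have expected volume at most
$2m/\La$. Let $e=xx'$ leave a cell of level $j$ containing $x$, and suppose that
$e$ is not a cross edge of $\mathcal P$. There are three possibilities.
\begin{itemize}
\item
The two ends have different levels. This has probability at most
$\sum_j\tau_e/R_j=2\tau_e/R$.
\item
They lie in different $j$-parts. This forces $\tau_e\geq w_0$, so it has
probability at most $\La^2\tau_e/R$.
\item
We have $m_j(x')<sw_j\leq m_j(x)$. This has probability at most
$\sum_j\tau_e/w_j=2\La^2\tau_e/R$.
\end{itemize}
By \eqref{tau} the expected number of such edges is at most $5\La^3m/R$. Fix an
outcome in which both quantities are at most three times these bounds. Then (1)
holds.

{\it The rows.}
For each $j$ choose a maximal set of vertices of level $j$ at mutual distances
greater than $4R_j$. The balls of radius $2R_j$ around these centers are disjoint
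and have volume at least $W$, so there are at most $2m/W$ centers. Partition
$V(\Gamma)$ into their Voronoi regions, breaking ties by a fixed order. The
regions are connected. In each of them fix a walk which traverses every edge of a
spanning tree twice.

In every $j$-block containing a cell of level $j$, choose a base point in such a
cell. For each Voronoi region, order the blocks with base point in the region by
the first visit of the walk to that point, and list their cells of level $j$ block
by block. This list is a row. The number of rows is at most $\La m/W$.

{\it The overlap.}
Let $C=C_i$ be as in (2), made of cells of level $j$. Let $\hC$ be the union of
the $j$-blocks meeting $C$. The base points are within $4R_j$ of a common center,
so $\hC$ has diameter at most $9R_j$.

A $0$-block contains at most one cell of level $0$. If $j\geq1$, a vertex $x$ of
level $j$ has $\rho(x)>R_j/2$, so its $j$-block has volume less than $W$. All but
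two of the $C_i$ of level $j$ meeting this block are contained in it. Hence every
$j$-block meets at most $\La^3+2$ of the $C_i$ of level $j$.

Let $\Gamma_i$ consist of the edges meeting $\hC_i$, together with the segment of
the walk between the first visits to its first and last base points. It is
connected. In each level an edge lies on at most two such segments and meets at
most two blocks. So it lies in at most $O(\log g)(2\La^3+6)\leq\La^4$ of the
$\Gamma_i$.

{\it The defect.}
Keep $C$, $\hC$ and $j$ as above, and set $\psi:=1_{\hC}\min\{1,m_j/w_j\}$. Then
$\psi=1$ on $C$. Moreover $|d\psi(e)|\leq\tau_e/w_j$, unless $j=0$ and $e$ is a
cross edge of $\mathcal P$. For edges meeting $\hC$ define
$$
\eta_C(e):=\begin{cases}
\La^3\tau_e+\La R&\text{if $e$ is a cross edge of $\mathcal P$},\\
\La^3\tau_e&\text{otherwise,}
\end{cases}
$$
and put $\eta_C=0$ on all other edges.

Fix $z\in\partial C$, and let $\xi$ be the flow on $\Gamma$ equal to the sign of
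$d\pi_z$ on outer edges and to $0$ on inner ones. Write $T\xi=c\,dh$. Then
$|dh|\leq|c\,dh|\leq\tau$, so $h$ is $1$-Lipschitz. Let $h':=\psi\cdot(h-h(z))$. On
an edge meeting $\hC$ we have $|dh'|\leq\tau+9R_j|d\psi|$. Therefore
$|c\,dh'|\leq\eta_C$ everywhere.

Let $T_C$ be the operator $T$ of the network obtained by collapsing $C$ to a
vertex. Applying it to the restriction of $c\,dh'$ to the outer edges, we obtain a
function $h''$, constant on $C$, such that
$$
\dv c\,dh''=\dv c\,dh'\ \text{ outside }C,\qquad|c\,dh''|\leq|T_C|\eta_C.
$$
The function $h-h'+h''$ is constant on $C$, and $\dv c\,d(h-h'+h'')=\dv\xi$
outside $C$. By \eqref{parts} and \eqref{const},
$$
n_C(z)\leq\sum_{e\in\delta C,\ z\in e}\bigl(2+\tau+\eta_C+|T_C|\eta_C\bigr)(e).
$$
The function being summed does not depend on $z$. Adding over $z$, and using
Fact~\ref{local} and $\eta_C\geq\tau\geq1$ on $\delta C$, we find
$$
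\deg n_C\leq2\La\,(\#\delta C)^{1/2}\,\|\eta_C\|_2.
$$
By (1) we have $\sum_i\#\delta C_i\leq2\La^4m/R$. By the overlap bound and
\eqref{tau},
$$
\sum_i\|\eta_{C_i}\|_2^2\leq2\La^4\bigl(\La^8m+\La^2R^2\cdot m/R^2\bigr)
\leq4\La^{12}m.
$$
The Cauchy--Schwarz inequality now gives $\sum_i\deg n_i\leq6\La^9m/\sqrt R$.
\end{proof}

\begin{nota}{\it The main result.}
It remains to find enough wells. If $\Gamma$ can be cut into small pieces, those
of Example~\ref{zero} use nearly all of its genus. Otherwise $\Gamma$ contains
many large expanders, and Lemma~\ref{strong} provides wells with room to spare.
\end{nota}

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $G$ be a
connected loopless graph of genus $g\geq2$, let $\kappa(G)$ be as in \ref{setup},
and let $0<\eps\leq1/2$. Suppose that $a=r+1$ and $b=g-d+r$ satisfy
$$
ab\leq(1-\eps)g,\qquad
\min\{a,b\}\geq\Bigl(\frac{\kappa(G)\log g}{\eps}\Bigr)^{C}.
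$$
Then $G$ has a divisor of degree $d$ and rank at least $r$.
\end{thm}

\begin{proof}
Set $\La:=A_0\kappa\log^2g/\eps$. By symmetry, and by choosing $C$ large, we may
assume $b\geq a\geq\La^{3000}$. In particular $\La\leq g$. Put
$$
\alpha_1:=\La^{-682},\qquad\alpha_2:=\La^{-74}.
$$

Lemma~\ref{decomp}, applied with $\alpha_1$ to the trivial partition, gives a
partition $\mathcal P_1$ with at most $m/\La^{680}$ cross edges. Call a class $X$
of $\mathcal P_1$ {\it huge} if $e(X)\geq20b/\alpha_1$.

\smallskip
{\it Case 1: the huge classes satisfy $\sum e(X)\geq g/\La^2$.}
By Lemma~\ref{strong}, $V(\Gamma)$ is a well of strength $b\geq a$ and of depth
$p\geq\alpha_1g/(100\La^2)\geq b$. Its defect is zero. Its divisor $A$ has degree
$g-1-p\leq d$, and has rank at least $r$ by Lemma~\ref{criterion}. Adding an
effective divisor to $A$ settles this case.

\smallskip
From now on the huge classes have fewer than $g/\La^2$ edges in total. Apply
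Proposition~\ref{cells} to $\mathcal P_1$ with $R=\La^{340}$ and
$W=\La^3b/\alpha_2$. The bound on the sum of the defects is then at most
$4g/\La^{160}$.

The cells and the complement of their union form a partition with at most
$m/\La^{336}$ cross edges. Refine it by Lemma~\ref{decomp} with $\alpha_2$. We
obtain a partition $\mathcal P_2$ with at most $m/\La^{72}$ cross edges. Call a
class $X$ of $\mathcal P_2$ {\it large} if $e(X)\geq b/\La$, it lies in a cell,
and it does not lie in a huge class.

\smallskip
{\it Case 2: the large classes satisfy $\sum e(X)\geq g/\La$.}
Define the weight of a union of cells as $\sum\lfloor\alpha_2e(X)/50\rfloor$, over
the large classes it contains. The total weight is at least $\alpha_2g/(100\La)$.
By Lemma~\ref{strong}, a union of cells of positive weight is a well of depth
equal to its weight and of strength
\begin{equation}\label{strength}
\alpha_2b/(20\La)\geq\La^{2900}.
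\end{equation}
If its weight is at least $20b$, its volume is at least $b/\alpha_2=W/\La^3$. Call
a cell heavy if its weight is at least $20b$, and light otherwise.

Suppose first that the light cells carry half of the total weight. In each row,
group successive light cells into sets of weight between $20b$ and $40b$. Less
than $20b$ is left over in each row, hence at most $80\alpha_2g/\La^2$ in all. Set
$t:=\La^{76}$. We obtain at least $\alpha_2g/(16000\La b)\geq4g/(tb)$ wells, with
overlap at most $\La^4$. At most $4g/(\La^{79}b)\leq g/(tb)$ of them have
$\deg n_i>b/\La^{81}$. Since $g/b\geq a$, we can choose $N=\lceil2a/t\rceil$ of the
others. For these
$$
b-a+Nt+2\La^5t\deg n_i\leq b+2a+2b\leq20b,
$$
and Proposition~\ref{many} applies.

Suppose now that the heavy cells carry half of the total weight. Apply
Proposition~\ref{cells}(2) to the family of all heavy cells. Those whose defect
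has degree more than one tenth of their weight have total weight at most
$40g/\La^{160}$. The others therefore have total weight at least
$\alpha_2g/(400\La)$, and each of them has depth at least $b+10a+4\deg n_i$. A
class of $\mathcal P_1$ carries weight at most $\alpha_2b/\alpha_1$, since the
huge ones carry none. So we can choose $N=\lceil\alpha_1a/\La^2\rceil$ of these
cells in distinct classes of $\mathcal P_1$. These classes have volume larger than
$2/\alpha_1$, so they are $\alpha_1$-expanders. With $q=a/N$ we have
$$
\La^3(q/\alpha_1)^2\leq\La^7/\alpha_1^4=\La^{2735}.
$$
By \eqref{strength}, Proposition~\ref{few} applies.

\smallskip
{\it Case 3: the large classes have fewer than $g/\La$ edges in total.}
A class of $\mathcal P_2$ with $e(X)\geq b/\La$ is large, or lies in a huge class,
or meets no cell. So these classes have at most $14g/\La$ edges in total.

We now discard the previous cells, and apply Proposition~\ref{cells} to
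$\mathcal P_2$ with $R=\La^{36}$ and $W=\La^3b$. Give a new cell $Y$ the weight
$e(Y)-\#Y$. Keep only the cells of positive weight which lie in a class with
$e(X)<b/\La$. Each has weight less than $b/\La$. As $m-\#V(\Gamma)=g-1$, part (1)
of the proposition shows that their total weight is at least
$$
g-1-\frac{4g}{\La^{32}}-\frac{12g}\La-\frac{14g}\La
\geq\Bigl(1-\frac{27}\La\Bigr)g.
$$

In each row, group successive cells into sets of weight between $(1+4/\La)b$ and
$(1+5/\La)b$. The weight left over is at most $8g/\La^2$, so we obtain at least
$(1-33/\La)g/b$ sets, each of volume at least $b$. By Example~\ref{zero} they are
wells of strength $1$ and depth at least $(1+4/\La)b$. Their overlap is at most
$\La^4$, and $\sum\deg n_i\leq4g/\La^8$. Hence the number of those with
$\deg n_i\leq b/\La^6$ is at least
$$
\Bigl(1-\frac{34}\La\Bigr)\frac gb\geq\Bigl(1-\frac{34}\La\Bigr)(1+\eps)a
\geq\Bigl(1+\frac2\La\Bigr)a.
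$$
Choose $N=\lceil(1+1/\La)a\rceil$ of them. Then
$$
b-a+N+2\La^5\deg n_i\leq b+\frac{2a}\La+\frac{2b}\La\leq\Bigl(1+\frac4\La\Bigr)b.
$$
Proposition~\ref{many}, with $t=1$, completes the proof.
\end{proof}

\begin{cor}\label{half}
There is an absolute constant $c>0$ such that, for $g$ sufficiently large, every
connected loopless graph $G$ of genus $g$ with $\kappa(G)\leq g^c$ has a divisor
of degree $g-1$ and rank at least $\sqrt g-g^{1/2-c}-2$.
\end{cor}

\begin{proof}
Take $c=1/(8C)$, $\eps=g^{-c}$ and $a=b=\lfloor\sqrt{(1-\eps)g}\rfloor$.
\end{proof}

\begin{remark}\label{sharp}
Consider a chain of $g$ loops in which each loop consists of two paths, of lengths
$2g$ and $2g+1$. This graph has $\kappa\leq3$, and it is generic in the sense of
\cite{CDPR}. By the main theorem of that paper it has no divisor of degree $d$ and
rank at least $r$ when $ab>g$. So the leading constants in Theorem~\ref{main} and
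Corollary~\ref{half} are optimal among the graphs to which they apply.
\end{remark}

\end{document}
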